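\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\OO{{\mathcal O}}
\def\EE{{\mathcal E}}
\def\GG{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\XX{{\mathcal X}}
\def\YY{{\mathcal Y}}
\def\ZZ{{\mathcal Z}}
\def\ee{{\mathbf e}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}
\title{Number, energies and thresholds of bound states of three bosons with large scattering length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Efimov's radial law for three identical bosons interacting by a short-range pair potential whose scattering length is large but finite. The number of bound states below a given energy is expressed as the integer part of a phase in which the potential enters only through the scattering length and one further parameter. It follows that the weakly bound states lie asymptotically on dilates of one universal curve, and that the scattering lengths at which they appear and disappear are asymptotic to two geometric progressions with ratio $e^{\pi/s_0}\approx 22.7$.
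\end{abstract}

\section{Introduction and main results}\label{intro}
The relative motion of three identical bosons in $\R^3$ is governed by the operator
\begin{equation}\label{H}
H_\lambda=-\nabla_x^2-\nabla_y^2+\lambda\left(V(x)+V\!\left(\tfrac12x+\tfrac{\sqrt3}2y\right)+V\!\left(\tfrac12x-\tfrac{\sqrt3}2y\right)\right).
\end{equation}
It acts on the symmetric functions in $L^2(\R^6)$, meaning those invariant under $(x,y)\mapsto(-x,y)$ and under the rotation
\begin{equation}\label{rot}
(x,y)\mapsto\left(-\tfrac12x+\tfrac{\sqrt3}2y,\,-\tfrac{\sqrt3}2x-\tfrac12y\right).
\end{equation}
Throughout, $V$ is real, even and measurable, and
\begin{equation}\label{decay}
|V(x)|\leq C(1+|x|)^{-\beta}\quad\text{for some}\ \beta>3 .
\end{equation}
It may change sign and need not be radial. We suppose that $V$ is \emph{resonant}: we have $-\nabla^2+V\geq0$, and $-\nabla^2\varphi+V\varphi=0$ has a solution with $\varphi(x)\sim1/|x|$ as $|x|\to\infty$.

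Let $\lambda\neq1$ be close to $1$. The two-body operator $-\nabla^2+\lambda V$ then annihilates a function of the form $1-a/|x|+o(1/|x|)$, and $a=a(\lambda)$ is the \emph{scattering length}. For $\lambda<1$ this operator is non-negative, and we put $\Sigma:=0$ and $\alpha:=1/a$. For $\lambda>1$ it has exactly one negative eigenvalue $\Sigma$, and we put $\alpha:=\sqrt{-\Sigma}$. In both cases
\begin{equation}\label{alpha}
\alpha\sim\frac1a\sim b(\lambda-1)\quad\text{as}\ \lambda\to1,
\end{equation}
with some $b>0$; see~\cite{KS} or Lemma~\ref{two} below. The essential spectrum of $H_\lambda$ is $[\Sigma,\infty)$. Let $E_1(\lambda)\leq E_2(\lambda)\leq\dots$ be the eigenvalues below $\Sigma$, repeated according to multiplicity. For $E\leq\Sigma$ let $N(\lambda,E)$ be the number of those less than $E$, and let $N(\lambda):=N(\lambda,\Sigma)$.

Efimov~\cite{E70,E71} predicted that the spectrum near $(\lambda,E)=(1,0)$ is ruled by the positive solution $s_0\approx1.00624$ of
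\begin{equation}\label{s0}
s\cosh\frac{\pi s}2=\frac8{\sqrt3}\sinh\frac{\pi s}6 .
\end{equation}
To state his prediction, write $E=-\kappa^2\leq\Sigma$ with $\kappa\geq0$ and
\begin{equation}\label{polar}
\alpha=R\cos\xi,\quad \kappa=-R\sin\xi,\quad\text{where}\ R>0\ \text{and}\ -\pi\leq\xi\leq-\frac\pi4 .
\end{equation}
The \emph{radial law} says that for small $R$ the eigenvalues lie on the curves
\begin{equation}\label{law}
R^2=\kappa_*^2\,e^{-2\pi n/s_0}\,e^{\Delta(\xi)/s_0},
\end{equation}
where $n$ is an integer, $\kappa_*$ depends on $V$, and the function $\Delta$ does not; see the survey~\cite{BH}. The endpoints of these curves are the scattering lengths at which a bound state meets the essential spectrum. It is through these endpoints that the effect was first observed~\cite{Kr}, and the ratio $e^{\pi/s_0}$ of consecutive ones was measured in~\cite{Hu}. For an early mathematical discussion of the conjectured universality see~\cite{AHW}.

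The rigorous work has mostly concerned the case $\lambda=1$, where $a$ is infinite. Yafaev~\cite{Y} proved that there are then infinitely many eigenvalues; see also~\cite{OS}. Sobolev~\cite{S} and Tamura~\cite{T93} showed that their number below $E$ is asymptotic to a constant multiple of $|\log|E||$. Individual eigenvalues at infinite scattering length were determined for models with zero-range forces in~\cite{MF,FFT,BFT}. For the logarithmic growth of $N(\lambda)$ as $\lambda$ increases to $1$ we refer to Tamura~\cite{T93,T94}. A leading term of this kind does not locate any of the curves~\eqref{law}. To our knowledge, the radial law at finite scattering length has not been proved for any pair potential. We will prove it, endpoints included, for all $V$ as above.

The function $\Delta$ comes from the equation of Skorniakov and Ter-Martirosian~\cite{STM},
\begin{equation}\label{stm}
\left(\sqrt{p^2+\kappa^2}-\alpha\right)G(p)=\frac4{\sqrt3\pi}\int_0^\infty\log\frac{p^2+p'^2+pp'+\frac34\kappa^2}{p^2+p'^2-pp'+\frac34\kappa^2}\;G(p')\,dp' .
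\end{equation}
The oscillation of its solutions was found by Danilov~\cite{D}. We need to know that the oscillating term is never absent, even at the two ends of the range of~$\xi$.

\begin{theorem}\label{phase}
Let $\alpha$ and $\kappa$ be given by~\eqref{polar} with $R=1$. The solutions of~\eqref{stm} for which $pG(p)$ is bounded on $(0,\infty)$ are the multiples of one solution, which satisfies
\begin{equation}\label{Delta}
pG(p)=\sin\!\left(s_0\log(2p)+\tfrac12\Delta(\xi)\right)+o(1)
\end{equation}
as $p\to\infty$. Here $\Delta\colon[-\pi,-\pi/4]\to\R$ is continuous and $\Delta(-\pi/2)=0$.
\end{theorem}

Our main result counts the eigenvalues of $H_\lambda$. In it and in the next theorem, upper signs refer to $\lambda>1$ and lower signs to $\lambda<1$.

\begin{theorem}\label{count}
Let $V$ be resonant and satisfy~\eqref{decay}. Then there exist $\kappa_*>0$, $\delta>0$ and integers $n_+$ and $n_-$ such that, for every $C_0>1$,
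\begin{equation}\label{main}
N(\lambda,E)=n_\pm+\left\lfloor\frac{s_0}\pi\log\frac{\kappa_*}R+\frac{\Delta(\xi)}{2\pi}+\OO\!\left(R^\delta\right)\right\rfloor
\end{equation}
as $\lambda\to1$, uniformly for $-C_0\alpha^2\leq E\leq\Sigma$.
\end{theorem}

As the error term stands inside the integer part, \eqref{main} gives $N(\lambda,E)$ exactly, except in thin neighborhoods of the curves~\eqref{law}. We have $n_+=n_-$ unless $H_1$ has a zero-energy state of finite kinetic energy; see Remark~\ref{regular}.

The method is modelled on Bergweiler's study~\cite{B} of entire solutions of linear $q$-difference equations. He rescales the Taylor coefficients so that the coefficients of their recurrence tend to constants exponentially fast. By extending a theorem of Poincar\'e type~\cite{AP,BL} he shows that the rescaled sequence is a non-zero combination of characteristic solutions, up to an exponentially small error. Under a condition on the characteristic roots, a comparison with the limiting equation then places the zeros near geometric progressions. For us the recurrence is replaced by the Faddeev equation, written in the logarithm of the momentum, and the characteristic roots are $\pm is_0$. Lemmas~\ref{poincare} and~\ref{ends} are the counterpart of the theorem of Poincar\'e type, and the spectral flow does the work of Rouch\'e's theorem. Our equation has infinite order, so a solution might a priori decay faster than the leading characteristic solutions. This difficulty is dealt with in Lemmas~\ref{outer} and~\ref{zero}.

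The passage from the Faddeev equation to a convolution operator on a long interval is due to Sobolev~\cite{S}, building on~\cite{Y}. Determinants of such operators were studied in this context in~\cite{ALM}. Our way of joining two half-line problems has a counterpart for manifolds with a long neck~\cite{N}.

Call $\lambda$ an \emph{$n$-th threshold} if it is a boundary point of the set where $N(\lambda)\geq n$, and put
\begin{equation}\label{apm}
a_-:=-\frac1{\kappa_*}\,e^{-\Delta(-\pi)/(2s_0)}
\quad\text{and}\quad
a_+:=\frac{\sqrt2}{\kappa_*}\,e^{-\Delta(-\pi/4)/(2s_0)} .
\end{equation}

\begin{theorem}\label{radial}
Let $V$, $\kappa_*$, $\delta$, $n_\pm$ and $C_0$ be as in Theorem~{\rm\ref{count}}. For $\lambda$ close to $1$ the eigenvalues $E_n(\lambda)\geq-C_0\alpha^2$ are simple and satisfy
\begin{equation}\label{energies}
\alpha^2-E_n(\lambda)=\kappa_*^2\,e^{-2\pi(n-n_\pm)/s_0}\,e^{\Delta(\xi)/s_0}\left(1+\OO\!\left(|a|^{-\delta}\right)\right),
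\end{equation}
where $\xi$ is the angle corresponding to $E=E_n(\lambda)$. The total number of bound states is
\begin{equation}\label{total}
N(\lambda)=n_\pm+\left\lfloor\frac{s_0}\pi\log\frac a{a_\pm}+\OO\!\left(|a|^{-\delta}\right)\right\rfloor .
\end{equation}
If $\varepsilon>0$ is small enough, then for all large $n$ there are $n$-th thresholds $\lambda_n^-\in(1-\varepsilon,1)$ and $\lambda_n^+\in(1,1+\varepsilon)$, and any choice of them satisfies
\begin{equation}\label{thresholds}
a(\lambda_n^\pm)=a_\pm\,e^{\pi(n-n_\pm)/s_0}\left(1+\OO\!\left(e^{-\delta n}\right)\right).
\end{equation}
\end{theorem}

Thus, as $\lambda$ increases through $1$, bound states first emerge along one geometric progression and are then absorbed along a second one. By~\eqref{alpha}, the quotients $(\lambda_n^\pm-1)/(\lambda_{n+1}^\pm-1)$ tend to $e^{\pi/s_0}$. The products $a_-\kappa_*$ and $a_+\kappa_*$ are the same for all potentials. Numerical work~\cite{BH,GME}, which we do not use, gives the values $-1.508$ and $0.0708$ for them.

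\section{Proof of Theorem~\ref{phase}}\label{sec2}
We write $c$ and $C$ for positive constants which may change from line to line. Inner products are linear in the second argument, and $f\otimes g$ is the operator $h\mapsto\langle g,h\rangle f$. Let $\GG:=L^2(S^2)$. Complex numbers are identified with multiples of the positive constant function of norm $1$ in $\GG$, and $\GG^\perp$ is the orthogonal complement of the constants.

Put $c_0:=2/(\sqrt3\pi^2)$. For $t\in\R$ let $T(t)$ be the operator on $\GG$ with kernel $c_0/(2\cosh t+\omega\cdot\omega')$, and let $T$ denote convolution with $T(t)$. We have $\|T(t)\|\leq Ce^{-|t|}$. The operator $T(t)$ preserves $\GG^\perp$, and it multiplies constants by
\[
T_0(t):=\frac4{\sqrt3\pi}\log\frac{2\cosh t+1}{2\cosh t-1}.
\]
Let $\widetilde u(\zeta):=\int_\R e^{\zeta t}u(t)\,dt$. For $|\re\zeta|<1$ the function $\sin\vartheta/(\cosh t+\cos\vartheta)$ has the transform $2\pi\sin(\zeta\vartheta)/\sin(\pi\zeta)$. Integration over $\pi/3\leq\vartheta\leq2\pi/3$ gives
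\begin{equation}\label{M}
\widetilde T_0(\zeta)=M(\zeta):=\frac8{\sqrt3}\,\frac{\sin(\pi\zeta/6)}{\zeta\cos(\pi\zeta/2)} .
\end{equation}
The zeros of $1-M$ are our characteristic roots.

\begin{lemma}\label{roots}
{\rm(a)} We have $\re M(\zeta)<0$ for $\re\zeta=\pm2$. The only zeros of $1-M$ with $|\re\zeta|\leq2$ are $\pm is_0$, and they are simple.

{\rm(b)} If $\mu\geq2\nu>0$, then the operator on $\GG^\perp$ with kernel $c_0/(\mu+\nu\,\omega\cdot\omega')$ has norm at most $2\nu/(3\mu^2)$.
\end{lemma}

\begin{proof}
For real $s$ we have
\[
\re M(\pm2+is)=-\frac8{\sqrt3\cosh(\pi s/2)}\int_0^{\pi/6}\cos(2\vartheta)\cosh(s\vartheta)\,d\vartheta<0 .
\]
Also, $M(\zeta)$ tends to $0$ exponentially as $|\im\zeta|\to\infty$. By the argument principle, $1-M$ has as many zeros as poles in the strip. The poles are $\pm1$, and they are simple. Since $M(0)>1$, there are two zeros on the imaginary axis, given by~\eqref{s0}. This proves~(a).

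For (b) we expand the kernel in powers of $\omega\cdot\omega'$. The constant term vanishes on $\GG^\perp$. The kernel $(\omega\cdot\omega')^j$ gives an operator of norm $4\pi/3$ if $j=1$, and of norm at most $4\pi/(j+1)$ if $j\geq2$, by Schur's test. It annihilates functions whose parity differs from that of $j$. Summing over odd and even $j$ separately, we obtain the bound $c_0\cdot\frac{4\pi}3\cdot\frac43\cdot\nu/\mu^2$, and $16\pi c_0/9<2/3$.
\end{proof}

In particular, the restriction $T^\perp(t)$ of $T(t)$ to $\GG^\perp$ satisfies
\begin{equation}\label{perp}
\int_\R e^{\eta t}\|T^\perp(t)\|\,dt\leq\int_\R\frac{\cosh\eta t}{6\cosh^2t}\,dt\leq\frac\pi6<1
\quad\text{for}\ |\eta|\leq1 .
\end{equation}
A linear combination $\sigma$ of $e^{is_0t}$ and $e^{-is_0t}$ will be called a \emph{wave}. It satisfies $T\sigma=\sigma$.

\begin{lemma}\label{poincare}
Let $0<\eta<1$ and $e^{\eta|t|}F\in L^2(\R,\GG)$. For each sign, the equation $(I-T)u=F$ has exactly one solution $u=\EE_\pm F$ with $e^{\pm\eta t}u\in L^2(\R,\GG)$. It does not change when $\eta$ is decreased, and
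\[
\|e^{\pm\eta t}\EE_\pm F\|\leq C\|e^{\pm\eta t}F\| .
\]
The difference $\EE_-F-\EE_+F$ is a wave bounded by $C\|F\|_{L^1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{roots} and~\eqref{perp}, the function $(I-\widetilde T(\zeta))^{-1}$ is meromorphic for $|\re\zeta|\leq\eta$ and bounded for large $|\im\zeta|$. Its only poles are $\pm is_0$. They are simple, and the residues are multiples of the projection onto the constants. By Plancherel's theorem, $\EE_\pm F$ is the inverse transform of $(I-\widetilde T)^{-1}\widetilde F$ along $\re\zeta=\pm\eta$ and obeys the stated bound. The other assertions follow by moving the line of integration.
\end{proof}

Next we allow exponentially decaying perturbations on a half-line. Fix $\delta\in(0,1/20]$. For a Hilbert space $\YY$ let $\HH:=\YY\oplus L^2((0,\infty),\GG)$ and $w:=I\oplus e^{\delta t}$. An \emph{end} is a pair $(D,B)$ of bounded self-adjoint operators on $\YY$ and $\HH$, respectively, such that $D$ is invertible and $w^4Bw^4$ is compact. Continuity of ends refers to the norm $\|D\|+\|w^4Bw^4\|$. With the compression $T_+$ of $T$ to $(0,\infty)$ we put
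\[
Q:=\bigl(D\oplus(I-T_+)\bigr)-B .
\]
This operator is also defined on $w\HH$. The end is \emph{regular} if $Q$ is injective on $w^{-1}\HH$.

Let $\XX$ be the direct sum of $w^{-1}\HH$, normed by $\|wu\|$, and the space of waves. We write its elements as $u=u^\circ+\sigma$. Since
\begin{equation}\label{wave}
(I-T_+)\sigma(t)=\int_{-\infty}^0T_0(t-t')\sigma(t')\,dt'=\OO(e^{-t}),
\end{equation}
$Q$ maps $\XX$ boundedly into $w^{-1}\HH$. For $u_1,u_2\in\XX$ with waves $\sigma_1,\sigma_2$ we have
\begin{equation}\label{green}
\begin{aligned}
\langle Qu_1,u_2\rangle-\langle u_1,Qu_2\rangle
&=\iint_{t'<0<t}T_0(t-t')\left(\overline{\sigma_1(t')}\sigma_2(t)-\overline{\sigma_1(t)}\sigma_2(t')\right)dt\,dt'\\
&=c_1\left(\overline{\sigma_1}\sigma_2'-\overline{\sigma_1'}\sigma_2\right),
\end{aligned}
\end{equation}
because the terms containing $B$, $u_1^\circ$ or $u_2^\circ$ cancel. Here, by Lemma~\ref{roots},
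\[
c_1=\frac1{s_0}\int_0^\infty tT_0(t)\sin(s_0t)\,dt=-\frac1{2s_0}\,\frac{d}{ds}M(is)\Big|_{s=s_0}>0 .
\]

\begin{lemma}\label{ends}
For every end, $Q\colon\XX\to w^{-1}\HH$ is a Fredholm operator of index~$1$. If $u\in w\HH$ and $Qu=0$, then $u\in\XX$ and $w^4u^\circ\in\HH$.

If the end is regular, then the kernel of $Q$ in $\XX$ is spanned by an element $U$ with wave $\sin(s_0t+\theta)$, where $\theta\in\R$, and
\begin{equation}\label{dist}
\operatorname{dist}_\XX(u,\C U)\leq C\|wQu\|\quad\text{for}\ u\in\XX .
\end{equation}
The regular ends form an open set. Locally on this set, $C$ can be taken constant and $U$ and $\theta$ continuous.
\end{lemma}

We call $\theta$ the \emph{phase} of the end. It is determined modulo $\pi$.

\begin{proof}
By Krein's theorem~\cite{K}, a scalar Wiener--Hopf operator on $L^2(0,\infty)$ whose symbol $1-\int_\R e^{ist}k(t)\,dt$, with $k\in L^1$, has no real zero is Fredholm, and its index is minus the winding number of the symbol. We apply this with $k(t)=e^{\delta t}T_0(t)$. The function $(1-M(\zeta))(\zeta^2-1)/(\zeta^2+s_0^2)$ has neither zeros nor poles for $|\re\zeta|\leq2$, tends to $1$ at infinity and is positive on the imaginary axis. So the winding number of $1-M$ along $\re\zeta=\delta$ is that of $(\zeta^2+s_0^2)/(\zeta^2-1)$, namely~$1$. On functions with values in $\GG^\perp$ the operator $e^{\delta t}(I-T_+)e^{-\delta t}$ is invertible by~\eqref{perp}. As $B$ is compact on $w^{-1}\HH$, the index of $Q$ on this space is $-1$. Adding the waves to the domain raises it to~$1$.

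Let $u\in w\HH$ and $Qu=0$. Extend the second component of $u$ by zero to $\R$ and apply $I-T$. The resulting function $F$ is $\OO(e^t)$ for $t<0$ and is given by $Bu$ for $t>0$. Hence $e^{4\delta|t|}F\in L^2$. By Lemma~\ref{poincare} the component equals $\EE_-F$, which is the sum of a wave and $\EE_+F$. This proves the second assertion.

The form on the right of~\eqref{green} is non-degenerate and vanishes on the waves of the kernel of $Q$. These waves therefore span a space of dimension at most $1$. For a regular end the wave determines the solution. As the index is $1$, the kernel is then one-dimensional and $Q$ is surjective, which gives~\eqref{dist}. The wave of a solution satisfies $\im(\overline\sigma\sigma')=0$ by~\eqref{green}, so it is a multiple of a real wave. Finally, surjectivity persists under small perturbations, with a uniformly bounded right inverse and a continuously varying kernel. In particular, the wave of the kernel stays non-zero.
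\end{proof}

We now attach an end to~\eqref{stm}. For $p,p'\in\R^3$ put $z:=(|p|^2+\kappa^2)^{1/2}$, define $z'$ likewise, and let
\begin{equation}\label{LS}
L_\kappa(p,p'):=\frac{c_0}{|p|^2+|p'|^2+p\cdot p'+\frac34\kappa^2},
\quad
S(p,p'):=\frac{L_\kappa(p,p')}{\sqrt{(z-\alpha)(z'-\alpha)}} .
\end{equation}
Since $\alpha\leq\kappa$, we have
\begin{equation}\label{low}
z-\alpha\geq\frac{|p|^2}{z+\kappa}
\quad\text{and}\quad
z-\alpha\geq c\,\frac{|p|^2(|p|+R)}{z^2}.
\end{equation}
For the second inequality note that $z\geq c(|p|+R)$ if $\alpha>0$, while $z-\alpha\geq c(|p|+R)$ if $\alpha\leq0$. Using $L_\kappa\leq C/(z^2+z'^2)$ and $\kappa\leq R$ we deduce that
\begin{equation}\label{Sbound}
S(p,p')\leq\frac C{|p||p'|}\,\frac{(|p|+R)^{1/2}}{(|p'|+R)^{3/2}}\quad\text{for}\ |p|\leq|p'| .
\end{equation}
These bounds hold for $\alpha=\kappa=R=0$ as well. The substitution
\begin{equation}\label{subst}
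p=Re^t\omega,\quad u(t,\omega)=|p|^{3/2}g(p)
\end{equation}
maps $L^2(\R^3)$ unitarily onto $L^2(\R,\GG)$. It turns the operator with kernel $S$ into an operator $S_\xi$ which depends only on $\xi$. Let $\YY_1:=L^2((-\infty,0),\GG)$ and $B_1(\xi):=S_\xi-(0\oplus T_+)$, so that the pair $(I,B_1(\xi))$ gives $Q=I-S_\xi$.

\begin{lemma}\label{outer}
The pairs $(I,B_1(\xi))$ with $-\pi\leq\xi\leq-\pi/4$ form a continuous family of regular ends. The solutions $u\in\XX$ of $u=S_\xi u$ are independent of $\omega$, and
\begin{equation}\label{uG}
u(\log p)=\sqrt{p(z-\alpha)}\,G(p)
\end{equation}
puts them in bijection with the solutions of~\eqref{stm}, for $R=1$, such that $pG(p)$ is bounded.
\end{lemma}

\begin{proof}
We take $R=1$. For $t,t'>0$ the kernel of $S_\xi$ is that of $T(t-t')$ multiplied by $1+\OO(e^{-t}+e^{-t'})$. Using~\eqref{Sbound} for the other values of $t$ and $t'$, we find that the kernel of $B_1(\xi)$ is bounded by $Ce^{-(|t|+|t'|)/2}$. Hence $w^4B_1(\xi)w^4$ is a Hilbert--Schmidt operator, and it is continuous in $\xi$ by dominated convergence.

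Put $\varrho^2:=|p|^2+|p'|^2$. Then $(z+\k\kappa)(z'+\kappa)\leq\varrho^2+4\kappa^2$. By Lemma~\ref{roots}(b) and~\eqref{low}, the operator-valued kernel of $S_\xi$ has on $\GG^\perp$ a norm not exceeding
\[
\frac23\,\frac{(|p||p'|)^{3/2}(\varrho^2+4\kappa^2)^{1/2}}{(\varrho^2+\frac34\kappa^2)^2}\leq\frac4{3\sqrt3}\,\bigl(2\cosh(t-t')\bigr)^{-3/2}.
\]
Here we used that $1+4x\leq\frac43(1+\frac34x)^4$ for $x\geq0$. The Cauchy--Schwarz inequality gives $\int_\R(2\cosh t)^{-3/2}dt\leq\sqrt\pi/2$. So $S_\xi$ has norm less than $1$ on $L^2(\R,\GG^\perp)$, and the solutions in $\XX$ do not depend on~$\omega$.

For such functions, integration over the angles turns $u=S_\xi u$ into~\eqref{stm}. If $pG(p)$ is bounded, then the right side of~\eqref{stm} is $\OO(p/z)$. Hence $|u(t)|\leq C\min\{e^{t/2},1\}$ by~\eqref{low}, and $u\in\XX$ by Lemma~\ref{ends}. Conversely, a solution $u\in\XX$ obeys the same bound by~\eqref{Sbound}, and then $pG(p)$ is bounded by~\eqref{low}.

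It remains to prove regularity. Let $u\in w^{-1}\HH$ be a solution, which we may take to be real. By~\eqref{Sbound} we have $pG(p)=\OO(p^{-\delta})$ as $p\to\infty$. If $\kappa=0$, we put $p=e^x$ and $\phi(x):=zG(p)$. If $\kappa>0$, we follow~\cite{MF,GME}: we put $p=\kappa\sinh x$ and $\phi(x):=zG(p)$, extend $\phi$ to an odd function, and use
\[
p^2+p'^2\pm pp'+\tfrac34\kappa^2=\tfrac14\kappa^2\bigl(2\cosh(x-x')\pm1\bigr)\bigl(2\cosh(x+x')\mp1\bigr).
\]
In either case~\eqref{stm} becomes
\begin{equation}\label{conv}
F:=T_0*\phi=\left(1-\frac\alpha z\right)\phi\quad\text{on}\ \R\setminus\{0\}.
\end{equation}
The function $\phi$ is bounded, except that for $\kappa>0$ we only know that $\phi(x)=\OO(1/|x|)$ near $0$. In that case integrals of $\phi$ are principal values. The function $F$ is smooth and bounded.

Put $\psi:=\phi-F=\alpha F/(z-\alpha)$. Suppose that $F(x)=\OO(e^{-\nu x})$ as $x\to+\infty$, as is true for $\nu=\delta$. Then $\widetilde\psi$ is holomorphic for $0<\re\zeta<\nu+1$, and it is $\OO(1+|\zeta|)$ in closed substrips. For $0<\re\zeta<\delta$ we have $\widetilde F=M\widetilde\phi$ and thus
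\[
\widetilde F=\frac M{1-M}\,\widetilde\psi .
\]
By Lemma~\ref{roots} there is $\eta>0$ such that $M/(1-M)$ is holomorphic for $0<\re\zeta<2+\eta$, and this function decays exponentially as $|\im\zeta|\to\infty$. Moving the line of integration in the inversion formula, we can replace $\nu$ by any number less than $\min\{\nu+1,2+\eta\}$. After two steps we have $\nu>2$, and $e^{2x}F(x)$ is a Schwartz function. Parseval's identity and~\eqref{conv} now give
\[
\int_\R e^{4x}\left(1-\frac\alpha z\right)\phi(x)^2\,dx=\frac1{2\pi}\int_\R\re M(2+is)\,|\widetilde\phi(2+is)|^2\,ds .
\]
The right side is not positive, by Lemma~\ref{roots}(a). Since $z>\alpha$ for $x\neq0$, it follows that $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{phase}]
By Lemmas~\ref{ends} and~\ref{outer} the solutions in question correspond to the multiples of $U=U^\circ+\sigma$, where $\sigma(t)=\sin(s_0t+\theta_1(\xi))$ with a continuous function $\theta_1$. For $t>0$ we have $U^\circ=T_+U^\circ-(I-T_+)\sigma+B_1(\xi)U$, and so $U^\circ(t)\to0$ as $t\to\infty$. In view of~\eqref{uG} this is~\eqref{Delta}, with
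\begin{equation}\label{theta1}
\theta_1(\xi)=s_0\log2+\tfrac12\Delta(\xi).
\end{equation}
For $\xi=-\pi/2$ we have $\alpha=0$, and~\eqref{conv} is solved by $\phi(x)=\sin(s_0x)$, where $x=\log(2p)+o(1)$. We may thus normalize $\Delta(-\pi/2)=0$.
\end{proof}

\section{Proof of Theorem~\ref{count}}\label{sec3}
We begin by joining two ends $(D_1,B_1)$ and $(D_2,B_2)$ along an interval of length~$r$. Objects belonging to the ends carry the subscripts $1$ and $2$. For
\[
\phi=(h_1,u,h_2)\in\HH^r:=\YY_1\oplus L^2((0,r),\GG)\oplus\YY_2
\]
we extend $u$ by zero to $\R$ and put $\phi_1:=(h_1,u)$ and $\phi_2:=(h_2,u(r-\cdot))$. Let $Q^r$ be the self-adjoint operator on $\HH^r$ defined by
\[
\langle\phi,Q^r\phi\rangle=\langle\phi_1,Q_1\phi_1\rangle+\langle\phi_2,Q_2\phi_2\rangle-\langle u,(I-T)u\rangle .
\]
It is a compact perturbation of $D_1\oplus I\oplus D_2$. If both ends are regular, we put
\[
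\Theta:=s_0r+\theta_1+\theta_2 .
\]

\begin{lemma}\label{glue}
Let the two ends vary in compact sets of regular ends, and let $r$ be sufficiently large.

{\rm(a)} If $|\sin\Theta|\geq e^{-\delta r}$, then $Q^r$ is invertible and $\|(Q^r)^{-1}\|\leq e^{2\delta r}$.

{\rm(b)} If $\sin\Theta=0$, then there exists $\phi\in\HH^r$ such that
\[
\|Q^r\phi\|+\|w^{-4}(\phi_1-U_1)\|\leq Ce^{-4\delta r}.
\]
\end{lemma}

\begin{proof}
To prove (a), suppose that $\|\phi\|=1$ and $\|Q^r\phi\|\leq e^{-2\delta r}$. We have to show that $|\sin\Theta|<e^{-\delta r}$. Write $(I-T)u=F_1+F_2$, with $F_1$ supported in $t\leq r/2$ and $F_2$ in $t\geq r/2$. On $(0,r)$ the function $(I-T)u$ is the sum of $Q^r\phi$, $B_1\phi_1$ and the reflection of $B_2\phi_2$. Outside this interval it equals $-Tu$. Hence $e^{4\delta|t|}F_1$ and $e^{4\delta|r-t|}F_2$ have bounded norms. By Lemma~\ref{poincare},
\[
u=\EE_-(F_1+F_2)=\sigma+\EE_+F_1+\EE_-F_2
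\]
with a wave $\sigma=\OO(1)$, and
\begin{equation}\label{middle}
\|e^{-4\delta|t-r/2|}(u-\sigma)\|_{L^2(\R)}\leq Ce^{-2\delta r}.
\end{equation}

Let $u_1\in\XX_1$ be obtained from $\phi_1$ by replacing $u$ with $\sigma$ for $t>r/2$. We claim that
\begin{equation}\label{almost}
\|wQ_1u_1\|\leq Ce^{-3\delta r/2}.
\end{equation}
On $\YY_1\oplus L^2((0,r/2),\GG)$ the vector $Q_1u_1$ differs from $Q^r\phi$ by three terms: the reflection of $B_2\phi_2$, and the images of $1_{t>r/2}(u-\sigma)$ under $B_1$ and under $T$. Each has norm $\OO(e^{-2\delta r})$ there, the last one by~\eqref{middle}, while $w\leq e^{\delta r/2}$. For $t>r/2$ we have
\[
Q_1u_1=-T\bigl(1_{t<r/2}(u-\sigma)\bigr)-B_1u_1 .
\]
The first term is $\OO(e^{-2\delta r}e^{-(t-r/2)})$ by~\eqref{middle}, and $\|w^4B_1u_1\|\leq C$. This proves~\eqref{almost}.

By~\eqref{dist} we have $u_1=b_1U_1+\OO(e^{-3\delta r/2})$ in $\XX_1$ for some $b_1\in\C$. The same argument at the other end produces a number $b_2$. Since $\|\phi\|=1$, we must have $|b_1|+|b_2|\geq c/\sqrt r$. Comparing the two resulting expressions for $\sigma$ gives
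\[
b_1\sin(s_0t+\theta_1)-b_2\sin(s_0(r-t)+\theta_2)=\OO(e^{-3\delta r/2}).
\]
Evaluation at a zero of each sine shows that $|\sin\Theta|\leq C\sqrt r\,e^{-3\delta r/2}$, as required.

In case (b) we may, after changing the sign of $U_2$ if necessary, assume that the reflected wave of $U_2$ is the wave $\sigma$ of $U_1$. Take $h_j$ to be the $\YY_j$-component of $U_j$, and put $u:=\sigma+U_1^\circ+U_2^\circ(r-\cdot)$ on $(0,r)$. By Lemma~\ref{ends} and its proof, $\|w^4U_j^\circ\|\leq C$. Hence $w^{-4}(\phi_j-U_j)$ and $1_{t>r}U_j^\circ$ have norm $\OO(e^{-4\delta r})$. On $(0,r)$ we have $(I-T)(1_{(0,r)}\sigma)=T(1_{t<0}\sigma)+T(1_{t>r}\sigma)$. So by~\eqref{wave} the vector $Q^r\phi$ is, up to $\OO(e^{-4\delta r})$, the sum of the restrictions of $Q_1U_1$ and of the reflection of $Q_2U_2$. Both vanish.
\end{proof}

We shall use the spectral flow of norm continuous paths of self-adjoint Fredholm operators with invertible endpoints~\cite{P}. Our sign convention is that it is the net number of eigenvalues crossing $0$ \emph{downwards}. It is additive, invariant under homotopies and under congruence by a continuous path of isomorphisms, and zero for paths of invertible operators. For decreasing paths it is non-negative. The spaces $\HH^r$ may be identified by dilation of the interval. This identification, like the one by translation used later, is strongly continuous, so that compact parts depend continuously on $r$ in norm.

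From now on the first end is $(I,B_1(\xi)+\tau\,\ee\otimes\ee)$, with $B_1(\xi)$ as in Lemma~\ref{outer}. Here $\tau$ is a small real parameter and $\ee(t):=e^{is_0t}$ for $t_0\leq t\leq t_0+\pi/s_0$, while $\ee(t):=0$ otherwise. The inner product of $\ee$ and $\sin(s_0t+\theta)$ has modulus $\pi/(2s_0)$. We can thus fix $t_0$ so large that $\langle\ee,U_1\rangle\neq0$ for $\tau=0$ and all $\xi$. For small $|\tau|$ the end is regular, with a continuous phase $\theta_1(\xi,\tau)$ extending~\eqref{theta1}. By~\eqref{green},
\[
c_1s_0\sin\bigl(\theta_1(\xi,\tau)-\theta_1(\xi,0)\bigr)=\tau\,\langle U_1(\xi,0),\ee\rangle\langle\ee,U_1(\xi,\tau)\rangle .
\]
We may therefore fix a small $\tau_0>0$ such that
\begin{equation}\label{shift}
c\leq\theta_1(\xi,\tau_0)-\theta_1(\xi,0)\leq1
\quad\text{and}\quad
c\leq\theta_1(\xi,0)-\theta_1(\xi,-\tau_0)\leq1
\end{equation}
for all $\xi$. Given a regular second end, we call $(r,\xi,\tau)$ \emph{admissible} if $|\sin\Theta|\geq e^{-\delta r}$.

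\begin{lemma}\label{flow}
Fix a regular second end. Consider a path of triples $(r,\xi,\tau)$, with $r$ sufficiently large and $|\tau|\leq\tau_0$, whose endpoints are admissible. Then the spectral flow of $Q^r$ along it equals the increment of $\lfloor\Theta/\pi\rfloor$.
\end{lemma}

\begin{proof}
The parameter set is convex, so the flow depends only on the endpoints. Let $\Lambda_j$ be the set of admissible triples with $\lfloor\Theta/\pi\rfloor=j$, where $j$ is large. For fixed $\xi$ and $\tau$ the corresponding values of $r$ form an interval, since $\log|\sin\Theta|$ is concave between its singularities. This interval contains the point where $\Theta=(j+\frac12)\pi$. Thus $\Lambda_j$ is path connected, and by Lemma~\ref{glue}(a) the flow between two of its points is zero.

It remains to show that the flow from $\Lambda_{j-1}$ to $\Lambda_j$ is $1$. Fix $\xi$ and choose $r$ such that $\Theta=j\pi$ for $\tau=0$. By~\eqref{shift} we have $(r,\xi,-\tau_0)\in\Lambda_{j-1}$ and $(r,\xi,\tau_0)\in\Lambda_j$. Let $P$ be the operator $Q^r$ for $\tau=-\tau_0$, and let $\phi$ be given by Lemma~\ref{glue}(b) for $\tau=0$. Then $P\phi=\tau_0\langle\ee,\phi\rangle\ee+\OO(e^{-4\delta r})$, and part (a) gives
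\[
\phi=\tau_0\langle\ee,\phi\rangle P^{-1}\ee+\OO(e^{-2\delta r}).
\]
As $\langle\ee,\phi\rangle\to\langle\ee,U_1\rangle\neq0$, we obtain $\tau_0\langle\ee,P^{-1}\ee\rangle\to1$ as $j\to\infty$. The operator $P-s\,\ee\otimes\ee$ fails to be invertible only when $s\langle\ee,P^{-1}\ee\rangle=1$, and then its kernel is spanned by $P^{-1}\ee$. So exactly one eigenvalue crosses $0$, downwards, as $s$ increases from $0$ to $2\tau_0$.
\end{proof}

We turn to the Schr\"odinger operator. Fix $\gamma\in(0,1]$ with $2\gamma<\beta-3$ and put $\delta:=\gamma/20$. Write $V=-Jv^2$, where $v:=|V|^{1/2}$ and $J$ is even with values $\pm1$. Then $(1+|x|)^\gamma v\in L^2(\R^3)$. For $z\geq0$ put
\[
k(z):=v(-\nabla^2+z^2)^{-1}v\quad\text{and}\quad q(\lambda,z):=\lambda^{-1}J-k(z).
\]
The kernel of $k(z)$ is $v(x)e^{-z|x-x'|}v(x')/(4\pi|x-x'|)$. Thus $k(z)$ is compact, $k$ has a bounded continuous derivative on $[0,\infty)$, and
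\begin{equation}\label{kprime}
k'(z)=-\frac1{4\pi}\,v\otimes v+\OO(z^\gamma).
\end{equation}
Put $\chi_0:=Jv\varphi/\sqrt{4\pi}$. Then $q(1,0)\chi_0=0$ and $\langle v,\chi_0\rangle=\sqrt{4\pi}$. For $\lambda=1$ we set $\alpha:=\Sigma:=0$. The next lemma is a form of the standard threshold analysis~\cite{KS}.

\begin{lemma}\label{two}
There exists $p_0>0$ such that the following holds for $\lambda$ near~$1$. For $z\geq p_0$ the operator $q(\lambda,z)$ has a uniformly bounded inverse, and for $0\leq z\leq2p_0$ so has its compression to $\chi_0^\perp$. For $0\leq z\leq2p_0$ there is an even function $\chi=\chi(\lambda,z)\in\chi_0+\chi_0^\perp$, continuously differentiable in $(\lambda,z)$, such that $q\chi\in\C\chi_0$ and $\chi(1,0)=\chi_0$. If also $z\geq\alpha$, then $d(\lambda,z):=\langle\chi,q\chi\rangle$ satisfies
\begin{equation}\label{d}
d(\lambda,z)=(z-\alpha)\bigl(1+\OO(z^\gamma+|\lambda-1|)\bigr)\geq\tfrac12(z-\alpha).
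\end{equation}
Moreover, \eqref{alpha} holds with relative errors $\OO(|\lambda-1|^\gamma)$.
\end{lemma}

\begin{proof}
The map $f\mapsto(-\nabla^2)^{-1}vf$ takes the kernel of $q(1,0)$ injectively to zero-energy solutions in the homogeneous Sobolev space $\dot H^1(\R^3)$. These minimize the non-negative form of $-\nabla^2+V$. The modulus of a real solution is thus a solution as well, and by Harnack's inequality a non-trivial real solution has no zeros. Hence the kernel is $\C\chi_0$. For $z>0$ the operator $q(\lambda,z)$ is invertible unless $-z^2$ is an eigenvalue of $-\nabla^2+\lambda V$, and $k(z)\to0$ as $z\to\infty$. The assertions about inverses follow by perturbation from $\lambda=1$. They yield a unique $\chi$ as stated.

Since the derivatives of $\chi$ are orthogonal to $q\chi$, it follows from~\eqref{kprime} that
\[
\partial_zd=-\langle\chi,k'(z)\chi\rangle=1+\OO(z^\gamma+|\lambda-1|).
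\]
In the same way $d(\lambda,0)=-b(\lambda-1)+\OO(|\lambda-1|^2)$, where $b:=\langle\chi_0,J\chi_0\rangle=\langle\chi_0,k(0)\chi_0\rangle>0$. The operator $q$ is invertible precisely when $d\neq0$, and then $q^{-1}=d^{-1}\chi\otimes\chi+\OO(1)$. So for $\lambda>1$ the number $\alpha$ is the only zero of $d(\lambda,\cdot)$. For $\lambda\neq1$ the solution defining the scattering length is $1+(-\nabla^2)^{-1}v\,q(\lambda,0)^{-1}v$, whence
\[
a=-\frac1{4\pi}\langle v,q(\lambda,0)^{-1}v\rangle=-\frac{1+\OO(|\lambda-1|)}{d(\lambda,0)}.
\]
The remaining claims follow by integrating $\partial_zd$ and, if necessary, decreasing~$p_0$.
\end{proof}

Let $\mathfrak h$ be the space of even functions in $L^2(\R^3)$. The map $\Gamma\Psi:=\sqrt3\,v(x)\Psi$ takes symmetric functions to $L^2(\R^3,\mathfrak h)$, and $H_\lambda=H_0-\lambda\Gamma^*J\Gamma$. Let $\Omega$ denote composition with~\eqref{rot}, and put
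\[
K(\kappa):=\Gamma(H_0+\kappa^2)^{-1}\Gamma^*=v(-\nabla_x^2-\nabla_y^2+\kappa^2)^{-1}(I+\Omega+\Omega^2)v
\]
and
\[
A(\lambda,\kappa):=\lambda^{-1}J-K(\kappa).
\]
By Hardy's inequality, $K(\kappa)$ is bounded also for $\kappa=0$. After Fourier transformation in $y$, with dual variable $p$, we have
\begin{equation}\label{A}
(A(\lambda,\kappa)f)(p)=q(\lambda,z)f(p)-(X_\kappa f)(p),
\end{equation}
where $X_\kappa$ has the operator-valued kernel
\begin{equation}\label{X}
\frac1{4\pi}L_\kappa(p,p')\,v_\ell\otimes v_{\ell'},\quad\text{with}\ \ell=\frac{p+2p'}{\sqrt3},\ \ell'=\frac{2p+p'}{\sqrt3}
\end{equation}
and $v_\ell(x):=v(x)\cos(\ell\cdot x)$. To see this, transform also in $x$ and use the rotated momentum $p'$ in place of the variable $\pm\ell$ dual to $x$. The Jacobian is $(2/\sqrt3)^3$, we have $|\ell|^2+|p|^2=\frac43(|p|^2+|p'|^2+p\cdot p')$, and $\Omega$ and $\Omega^2$ contribute equally.

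The operator $X_\kappa$ is compact, since $1_{|p|<s}X_\kappa$ is a Hilbert--Schmidt operator and $\|1_{|p|>s}X_\kappa\|\leq C/s^2$. By scaling, $L_\kappa-L_0$ has norm $C\kappa$ in $L^2(\R^6)$, so that
\begin{equation}\label{Xdiff}
\|X_\kappa-X_0\|\leq C\kappa .
\end{equation}
For $-\kappa^2<\Sigma$ the operator $A(\lambda,\kappa)$ is Fredholm, by~\eqref{A}. The map $f\mapsto\Psi:=(H_0+\kappa^2)^{-1}\Gamma^*f$ is an isomorphism from its kernel onto that of $H_\lambda+\kappa^2$, and $\langle f,\partial_\kappa Af\rangle=2\kappa\|\Psi\|^2$. For large $\kappa$ it is invertible. Therefore the spectral flow of $A$ along any path in the region $-\kappa^2<\Sigma$ is the increment of $N(\lambda,-\kappa^2)$.

Let $\YY_2$ consist of all $h\in L^2(\R^3,\mathfrak h)$ with $h(p)\perp\chi_0$ for $|p|<p_0$. For $g\in L^2(\{|p|<p_0\})$ and $h\in\YY_2$ put
\[
W(g,h)(p):=d(\lambda,z)^{-1/2}g(p)\chi(\lambda,z)+h(p),
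\]
the first term being omitted for $|p|\geq p_0$. If $R$ is small and $-\kappa^2<\Sigma$, then $W$ is an isomorphism onto $L^2(\R^3,\mathfrak h)$ which is continuous in $(\lambda,\kappa)$. By~\eqref{subst} we identify its domain with $\HH^r$, where
\[
r:=\log\frac{p_0}R .
\]
The variable at the second end is then $r-t=\log(p_0/|p|)$, which does not involve~$R$. For $(\lambda,\kappa)=(1,0)$ the formula for $W$ defines an unbounded map~$W_0$.

\begin{lemma}\label{reduce}
There is an end $(D_2,B_2)$, independent of $\lambda$ and $\kappa$, such that the operator $Q^r$ formed from $(I,B_1(\xi))$ and $(D_2,B_2)$ satisfies
\[
\|W^*AW-Q^r\|\leq CR^{\gamma/8}.
\]
\end{lemma}

\begin{proof}
Since $q\chi$ is orthogonal to $\chi_0^\perp$, we have
\[
W^*AW=\bigl((I-S)\oplus D(\lambda,\kappa)\bigr)-Y(\lambda,\kappa),
\quad Y:=W^*X_\kappa W-(S\oplus0).
\]
Here $S$ has the kernel~\eqref{LS}, restricted to $|p|,|p'|<p_0$, and $D$ is the compression of multiplication by $q(\lambda,z)$ to $\YY_2$. By Lemma~\ref{two}, $D_2:=D(1,0)$ is invertible, and $D(\lambda,\kappa)=D_2+\OO(R)$.

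Write $Y$ as a block matrix with respect to $(g,h)$. Its kernels are defined also for $(\lambda,\kappa)=(1,0)$, and the next three bounds include this case. From~\eqref{d}, \eqref{X} and $\|v_\ell-v\|\leq C|\ell|^\gamma$, followed by~\eqref{Sbound}, we get
\begin{equation}\label{Ygg}
|Y_{gg}(p,p')|\leq C(|p|+|p'|+R)^\gamma S(p,p')\leq C(|p||p'|)^{(\gamma-3)/2}.
\end{equation}
Furthermore,
\begin{equation}\label{Ygh}
\|Y_{gh}(p,p')\|\leq\frac C{\sqrt{z-\alpha}\,(z^2+|p'|^2)} .
\end{equation}
The integral over $p'$ of the square of the right side is $C/(z(z-\alpha))$, which is at most $C/|p|^2$ by~\eqref{low}. Together,
\begin{equation}\label{rows}
\int\left(|Y_{gg}(p,p')|^2+\|Y_{gh}(p,p')\|^2\right)dp'\leq C|p|^{\gamma-3}.
\end{equation}
The block $Y_{hh}$ is a compression of $X_\kappa$. Put $B_2:=Y(1,0)$. The weight $w^4$ multiplies $g$ by $(p_0/|p|)^{4\delta}$, and $8\delta<\gamma$. So~\eqref{Ygg} and~\eqref{rows} show that $(D_2,B_2)$ is an end.

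Let $\varrho:=R^{1/4}$. By~\eqref{rows}, compressing $Y(\lambda,\kappa)$ or $B_2$ to the subspace where $g$ vanishes for $|p|<\varrho$ causes an error $\OO(\varrho^{\gamma/2})$. For $|p|\geq\varrho$ the factors $d^{-1/2}\chi$ and $(z-\alpha)^{-1/2}$ are $\OO(\varrho^{-1/2})$, and they differ from their values at $(1,0)$ by $\OO(R\varrho^{-3/2})$. By~\eqref{Xdiff} and the corresponding bound for $L_\kappa-L_0$, the two compressions differ by $\OO(R\varrho^{-2})$. Hence $Y(\lambda,\kappa)=B_2+\OO(R^{\gamma/8})$. In $Q^r$ the operator $B_2$ is compressed to the subspace where $g$ vanishes for $|p|<R$, which causes a further error $\OO(R^{\gamma/2})$.
\end{proof}

The end $(D_2,B_2)$ depends on $V$, and we do not know that it is regular. Let $\ZZ$ be the kernel of $Q_2$ in $w^{-1}\HH_2$. It has finite dimension, by Lemma~\ref{ends}. For $\psi\in\ZZ$ put
\[
f:=W_0\psi,\quad f_R:=1_{|p|>R}f\quad\text{and}\quad\psi_R:=W^{-1}f_R .
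\]
The following lemma will imply that these vectors only add a constant to the count on either side of $\lambda=1$.

\begin{lemma}\label{zero}
For $\psi\in\ZZ$ we have $f\in L^2(\R^3,\mathfrak h)$ and $A(1,0)f=0$. If $R$ is small, then
\begin{equation}\label{z1}
\|W^*AW\psi_R\|+|\langle\ee,\psi_R\rangle|\leq CR^{3/4}\|\psi\|
\end{equation}
and
\begin{equation}\label{z2}
\operatorname{sgn}(1-\lambda)\,\langle\psi_R,W^*AW\psi_R\rangle\geq\left(c|\lambda-1|-CR^{3/2}\right)\|\psi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ have components $g$ and $h$, with $\|\psi\|=1$. The constants below are uniform since $\dim\ZZ<\infty$. The equation $Q_2\psi=0$ says that $q(1,|p|)f(p)=F(p)$, where $F:=X_0f$. We first improve the known decay of $f$. If $|p|^{-\nu}g\in L^2$ with $0<\nu<1$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{F}
\|F(p)\|\leq C|p|^{\nu-1}+C\int\frac{\|h(p')\|}{|p|^2+|p'|^2}\,dp'
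\quad\text{for}\ |p|<p_0 .
\end{equation}
The integral is $\OO(|p|^{-1/2})$, so $\|F(p)\|=\OO(|p|^{\delta-1})$.

Suppose that $\|F(p)\|=\OO(|p|^{\nu-1})$ for $|p|<p_0$, with $0<\nu<1$. By Lemma~\ref{two} we then have $\|h(p)\|=\OO(|p|^{\nu-1})$ and $g(p)=\OO(|p|^{\nu-3/2})$. In particular, the integral in~\eqref{F} is bounded. Regard $u:=|p|^{3/2}g$ as a function of $t=\log(p_0/|p|)$, extended by zero to $t<0$. Then $u=\OO(e^{-\nu t})$. For $t>0$, the first bound in~\eqref{Ygg} and~\eqref{Ygh} yield
\[
\|(I-T)u(t)\|\leq C\int_0^\infty e^{-|t-t'|-\gamma\min\{t,t'\}-\nu t'}dt'+Ce^{-t}.
\]
For $t<0$ the left side is $\OO(e^t)$. Lemma~\ref{poincare} now shows that $e^{\nu't}u\in L^2$ whenever $0<\nu'<\min\{\nu+\gamma,1\}$. By~\eqref{F} we may replace $\nu$ with $\nu'$. After finitely many steps we reach $\nu=3/4$, so that
\begin{equation}\label{f}
\|f(p)\|\leq C|p|^{-5/4}\quad\text{for}\ |p|<p_0 .
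\end{equation}
Thus $f\in L^2$ and $Jf=K(0)f$. Since $K(0)\geq0$ and $Jf\neq0$, we also have $\langle f,Jf\rangle\geq c$.

Write $A(\lambda,\kappa)f_R=(\lambda^{-1}-1)Jf_R+\rho$. Then $\rho=-X_\kappa f_R$ for $|p|<R$, while
\[
\rho=\bigl(k(|p|)-k(z)\bigr)f+(X_0-X_\kappa)f_R+X_0(f-f_R)\quad\text{for}\ |p|>R .
\]
We have $\|k(|p|)-k(z)\|\leq CR^2/|p|$ and $|L_0-L_\kappa|\leq CR^2(|p|^2+|p'|^2)^{-2}$. Hence~\eqref{f} gives
\[
\|\rho(p)\|\leq\frac{CR^{7/4}}{(|p|+R)^2}\quad\text{for}\ |p|<p_0,
\quad\text{and}\quad
\|1_{|p|>p_0}\rho\|\leq CR^{7/4}.
\]
It follows that $\langle f_R,\rho\rangle=\OO(R^{3/2})$. As $\langle f_R,Jf_R\rangle\to\langle f,Jf\rangle$, this proves~\eqref{z2}. It also follows that $\|Af_R(p)\|\leq CR(|p|+R)^{-5/4}$ for $|p|<p_0$. Since $1/d\leq C(|p|+R)/|p|^2$ by~\eqref{low} and~\eqref{d}, we obtain
\[
\|W^*Af_R\|^2\leq CR^2\int_0^{p_0}(s+R)^{-3/2}ds+CR^2\leq CR^{3/2}.
\]
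Finally, on the support of $\ee$ the modulus $|p|$ is comparable to $R$, and the $g$-component of $\psi_R$ is $\OO(R^{1/2}R^{-5/4})$. Its norm there is thus $\OO(R^{3/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Choose $p_1\in(0,p_0)$ such that multiplication by $1_{|p|>p_1}$ is injective on $\ZZ$. Let $\Pi$ be the orthogonal projection onto $1_{|p|>p_1}\ZZ$. It maps $\ZZ$ bijectively onto its range. Consider the two ends $(D_2,B_2\pm\Pi)$. If $u\in\XX_2$ and $(Q_2\mp\Pi)u=0$, then pairing with the elements of $\ZZ$ and using~\eqref{green} gives $\Pi u=0$, and hence $Q_2u=0$. If in addition $u\in w^{-1}\HH_2$, then $u\in\ZZ$ and so $u=0$. Thus both ends are regular, and they have the same phase $\theta_2$. Put $\kappa_*:=2p_0e^{\theta_2/s_0}$. By~\eqref{theta1},
\begin{equation}\label{Theta}
\Theta(r,\xi,0)=s_0\log\frac{\kappa_*}R+\frac{\Delta(\xi)}2 .
\end{equation}

Let $Q^r_\pm$ be formed from $(I,B_1(\xi)+\tau\,\ee\otimes\ee)$ and $(D_2,B_2\pm\Pi)$. For small $R$ and $-\kappa^2<\Sigma$ put $A_\tau:=W^*AW-\tau\,\ee\otimes\ee$, and consider the polygonal path with vertices
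\begin{equation}\label{path}
A_0,\quad A_\tau,\quad A_\tau\mp\Pi,\quad Q^r_\pm .
\end{equation}
Modulo compact operators it lies within $\OO(R)$ of $I\oplus D_2$, so it consists of Fredholm operators. It depends continuously on $(\lambda,\kappa,\tau)$.

Suppose that $\pm(\lambda-1)>0$ and $\kappa^2\leq2C_0\alpha^2$, so that $|\lambda-1|\geq cR$, and that $(r,\xi,\tau)$ is admissible. We claim that for small $R$ the last two segments of~\eqref{path} consist of invertible operators. For the last one this follows from Lemmas~\ref{glue}(a) and~\ref{reduce}, since $2\delta<\gamma/8$. They also give
\begin{equation}\label{inv}
\|(A_\tau\mp\Pi)^{-1}\|\leq CR^{-2\delta}.
\end{equation}
For the middle segment, let $(A_\tau\mp s\Pi)\phi=0$ with $0\leq s\leq1$. As $\Pi\psi_R\to\Pi\psi$ for $R\to0$, we can write $\phi=\psi_R+m$ with $\psi\in\ZZ$ and $\Pi m=0$. Pairing the equation with $\psi_R$ and using Lemma~\ref{zero}, we find that
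\[
c(R+s)\|\psi\|^2\leq\mp\langle\psi_R,(A_\tau\mp s\Pi)\psi_R\rangle\leq|\langle A_\tau\psi_R,m\rangle|\leq CR^{3/4}\|\psi\|\|m\| .
\]
Consequently,
\[
\|(A_\tau\mp\Pi)m\|=\|(A_\tau\mp s\Pi)\psi_R\|\leq C(R^{3/4}+s)\|\psi\|\leq CR^{1/2}\|m\| .
\]
By~\eqref{inv} this forces $m=0$, and then $\psi=0$. The claim is proved.

Assume in addition that $-\kappa^2$ is not an eigenvalue of $H_\lambda$, and let $n(\tau)$ be the spectral flow along the first segment of~\eqref{path}. Join two triples $(\lambda,\kappa,\tau)$ satisfying all these assumptions, with the same sign, by a path. Along it the flow of $A_0$ is the increment of $N(\lambda,-\kappa^2)$, and by Lemma~\ref{flow} that of $Q^r_\pm$ is the increment of $\lfloor\Theta/\pi\rfloor$. Homotopy invariance therefore provides integers $n_\pm$ such that
\begin{equation}\label{final}
N(\lambda,-\kappa^2)+n(\tau)=n_\pm+\left\lfloor\frac{\Theta(r,\xi,\tau)}\pi\right\rfloor .
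\end{equation}
They do not depend on $C_0$, as the parameter sets increase with $C_0$.

If $(r,\xi,0)$ is admissible, then~\eqref{main} follows from~\eqref{Theta} and~\eqref{final} with $\tau=0$. Otherwise $\Theta(r,\xi,0)=j\pi+\OO(R^\delta)$ for some integer $j$. By~\eqref{shift} the triples with $\tau=-\tau_0$ and $\tau=\tau_0$ are then admissible, and the integer parts in~\eqref{final} are $j-1$ and $j$. Since $n(-\tau_0)\leq0\leq n(\tau_0)$, we get
\[
j-1\leq N(\lambda,-\kappa^2)-n_\pm\leq j,
\]
and~\eqref{main} holds again.

The constants obtained do not depend on the distance from $E$ to the spectrum. Now $N(\lambda,\cdot)$ is continuous from the left on $(-\infty,\Sigma]$, and $\Delta$ is continuous on the closed interval $[-\pi,-\pi/4]$. Passing to the limit from below, we obtain~\eqref{main} also when $E$ is an eigenvalue or $E=\Sigma$.
\end{proof}

\begin{remark}\label{regular}
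If $\psi\in\ZZ\setminus\{0\}$, then by Lemma~\ref{zero} the function $\Psi:=H_0^{-1}\Gamma^*f$ is a non-trivial symmetric solution of $H_1\Psi=0$ in $\dot H^1(\R^6)$. If there is no such solution, then $\Pi=0$ and the middle segment of~\eqref{path} disappears. In that case $n_+=n_-$, and the restriction $E\geq-C_0\alpha^2$ can be replaced by $E\to0$.
\end{remark}

\section{Proof of Theorem~\ref{radial}}\label{sec4}
Put
\[
\Phi(\lambda,E):=\frac{s_0}\pi\log\frac{\kappa_*}R+\frac{\Delta(\xi)}{2\pi}.
\]
In the range of Theorem~\ref{count} the radius $R$ is comparable to $1/|a|$. For every integer $n$ we thus have
\begin{equation}\label{impl}
\begin{aligned}
\Phi(\lambda,E)&\geq n-n_\pm-C|a|^{-\delta}&&\text{if}\ N(\lambda,E)\geq n,\\
\Phi(\lambda,E)&\leq n-n_\pm+C|a|^{-\delta}&&\text{if}\ N(\lambda,E)<n.
\end{aligned}
\end{equation}
The second case occurs for $E=E_n(\lambda)$, and the first one for all slightly larger $E$. Since $\Phi$ is continuous, we obtain
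\[
\Phi(\lambda,E_n(\lambda))=n-n_\pm+\OO\!\left(|a|^{-\delta}\right).
\]
For large $|a|$ this shows that $E_n(\lambda)$ determines $n$, so the eigenvalue is simple. Solving for $R^2=\alpha^2-E_n(\lambda)$ gives~\eqref{energies}.

Now let $E=\Sigma$. For $\lambda<1$ we have $\xi=-\pi$ and $R=1/|a|$. For $\lambda>1$ we have $\xi=-\pi/4$ and $R=\sqrt2\,\alpha$, where $\alpha a=1+\OO(|a|^{-\gamma})$ by Lemma~\ref{two}. By~\eqref{apm}, in both cases
\[
\Phi(\lambda,\Sigma)=\frac{s_0}\pi\log\frac a{a_\pm}+\OO\!\left(|a|^{-\gamma}\right),
\]
and~\eqref{total} follows.

In particular, if $\varepsilon$ is small, then $N(\lambda)$ is locally bounded for $0<|\lambda-1|\leq\varepsilon$ and tends to $\infty$ as $\lambda\to1$. So for large $n$ both $(1-\varepsilon,1)$ and $(1,1+\varepsilon)$ contain $n$-th thresholds, and these tend to $1$ as $n\to\infty$. Both cases of~\eqref{impl} occur, with $E=\Sigma$, in every neighborhood of an $n$-th threshold $\lambda_n^\pm$. Hence
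\[
\frac{s_0}\pi\log\frac{a(\lambda_n^\pm)}{a_\pm}=n-n_\pm+\OO\!\left(|a(\lambda_n^\pm)|^{-\delta}\right).
\]
As $\pi/s_0>1$, this implies~\eqref{thresholds}.\qed

\end{document}
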